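\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\hM}{\widehat{M}}
\DeclareMathOperator{\tr}{tr}
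\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title[Optimal stability in the anisotropic Calder\'on problem]{Optimal stability for potentials in the anisotropic Calder\'on problem at any fixed frequency on arbitrary manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stability of determining a potential from boundary measurements at one frequency $\lambda\ge0$ on a compact Riemannian manifold of dimension at least two. With no assumption on the geometry, we show that a perturbation of spatial frequency $N$ is determined with Lipschitz constant $\exp(C(1+\lambda+N))$. This gives a logarithmic stability estimate whose exponent is optimal already in the Euclidean ball. The proof is based on a Carleman estimate near the diagonal of the product of the manifold with itself.
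\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge2$ with nonempty smooth boundary. Given a frequency $\lambda\ge0$ and a possibly complex potential $q\in L^\infty(M)$, consider the problem
\begin{equation}\label{eq:bvp}
\left\{\begin{aligned}
(-\Delta_g+q-\lambda^2)u&=0\quad\text{in } M,\\
u&=f\quad\text{on }\partial M.
\end{aligned}\right.
\end{equation}
If \eqref{eq:bvp} is uniquely solvable, it defines the Dirichlet to Neumann map (DN map)
\[
\Lambda_q^\lambda:H^{1/2}(\partial M)\to H^{-1/2}(\partial M),\qquad \Lambda_q^\lambda f=\partial_\nu u|_{\partial M}.
\]
Unique solvability is assumed whenever a DN map appears, and $\norm{\cdot}_*$ denotes the operator norm. We ask how small $\Lambda_{q+p}^\lambda-\Lambda_q^\lambda$ can be in comparison with the perturbation $p$.

Following Ma, Sahoo and Salo \cite{MSS}, define the frequency function of $p\in H^s(M)$ by
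\[
N_s(p)=\frac{\norm{p}_{H^s(M)}}{\norm{p}_{L^2(M)}},\qquad N_s(0)=0 .
\]
Thus $N_s(p)^{1/s}$ is comparable to $N$ if $p$ oscillates at spatial frequency $N$. It is proved in \cite{MSS} that $\Lambda_{q+p}^\lambda=\Lambda_q^\lambda$ implies $p=0$ if $M$ is nontrapping, its geodesic ray transform is stably invertible, and $\lambda$ is large in terms of $N_s(p)$ and of Sobolev bounds for the potentials. The corresponding stability question is discussed in \cite[Remarks 5.1 and 5.2]{MSS}. Our main result is a stability estimate in terms of the frequency function which holds on every manifold and at every frequency.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be as above, and let $s>\frac n2$ and $B>0$. There is a constant $C=C(M,g,s,B)$ such that
\begin{equation}\label{eq:main}
\norm{p}_{L^2(M)}\le \exp\big(C(1+\lambda+N_s(p)^{1/s})\big)\,\norm{\Lambda_{q+p}^\lambda-\Lambda_q^\lambda}_*
\end{equation}
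whenever $\lambda\ge0$, $p\in H^s(M)$, $\norm{q}_{L^\infty}\le B$ and $\norm{q+p}_{L^\infty}\le B$.
\end{theorem}

In terms of an a priori bound for $p$, the result takes the following form.

\begin{corollary}\label{cor:log}
In the setting of Theorem \ref{thm:main}, suppose that $\norm{p}_{H^s(M)}\le B$ and $\norm{\Lambda_{q+p}^\lambda-\Lambda_q^\lambda}_*\le\varepsilon<1$. Then, with $C=C(M,g,s,B)$,
\[
\norm{p}_{L^2(M)}\le Ce^{C\lambda}\varepsilon^{1/2}+C\big(1+\lambda+|\log\varepsilon|\big)^{-s}.
\]
\end{corollary}

\begin{remark}
The power $N_s(p)^{1/s}$ in Theorem \ref{thm:main} and the exponent $s$ in Corollary \ref{cor:log} cannot be improved, even for the Euclidean ball; see Remark \ref{rem:sharp}. It is in this sense that the estimates are optimal. We do not claim that the factor $e^{C\lambda}$ is optimal. The constants come from an argument by contradiction and are not explicit.
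\end{remark}

The sharp dependence on the frequency function also gives Lipschitz and H\"older estimates. Let $\phi_1,\phi_2,\dots$ be an orthonormal basis of Neumann eigenfunctions of $-\Delta_g$, with eigenvalues $\mu_1^2\le\mu_2^2\le\dots$, where $\mu_l\ge0$.

\begin{corollary}\label{cor:holder}
Let $\norm{q}_{L^\infty},\norm{q+p}_{L^\infty}\le B$, and write $p=\sum c_l\phi_l$ and $\varepsilon=\norm{\Lambda_{q+p}^\lambda-\Lambda_q^\lambda}_*$.
\begin{enumerate}
\item[(a)] If $c_l=0$ for $l>m$, then $\norm{p}_{L^2}\le\exp(C(\lambda+m^{1/n}))\,\varepsilon$, where $C=C(M,g,B)$.
\item[(b)] If $\sum e^{2\delta\mu_l}|c_l|^2\le B^2$ for some $\delta>0$, then $\norm{p}_{L^2}\le Ce^{C\lambda}\varepsilon^\theta$, where $C$ and $\theta>0$ depend on $M,g,B,\delta$.
\end{enumerate}
\end{corollary}

All of these follow from a quantitative completeness theorem for products of solutions.

\begin{theorem}\label{thm:products}
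Let $(M,g)$, $s$ and $B$ be as in Theorem \ref{thm:main}. Let $\lambda\ge0$ and $\norm{q_k}_{L^\infty}\le B$ for $k=1,2$. Suppose that $p\in H^s(M)$ satisfies
\begin{equation}\label{eq:hyp}
\Big|\int_M p\,u_1u_2\,dV_g\Big|\le\varepsilon\norm{u_1}_{H^1(M)}\norm{u_2}_{H^1(M)}
\end{equation}
for all $u_k\in H^1(M)$ solving $(-\Delta_g+q_k-\lambda^2)u_k=0$. Then
\[
\norm{p}_{L^2(M)}\le\exp\big(C(1+\lambda+N_s(p)^{1/s})\big)\,\varepsilon,\qquad C=C(M,g,s,B).
\]
\end{theorem}

Let us describe earlier work. In Euclidean domains with $n\ge3$, uniqueness is due to Sylvester and Uhlmann \cite{SU87} and logarithmic stability to Alessandrini \cite{Al88}. Mandache \cite{Ma01} showed that a logarithm is unavoidable; see \cite{KRS21} for general geometries. Estimates whose exponent grows with the smoothness, and estimates which improve with the frequency, can be found in \cite{No11,IN12,INUW14}. These positive results use complex geometrical optics solutions. On manifolds such solutions are available for $n=2$ \cite{Bu08,GT11} and in the presence of a conformal product structure \cite{DKSU09,DKLS16}. On the admissible manifolds of \cite{DKSU09}, Caro and Salo \cite{CS14} proved an estimate of double logarithmic type.

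Uhlmann and Wang \cite{UW21} replaced the product structure by a large frequency and the geodesic ray transform. This approach was developed in \cite{MSS}, and for connections, metrics and media with caustics in \cite{St24,CKSU26,Caustics}. Recently, uniqueness for arbitrary smooth metrics in dimensions $n\ge3$ at zero frequency was obtained in \cite{OAIa}, and extended to connections in \cite{OAIb}. For potentials and linearized problems see also \cite{UW26,BLU26,Lin}. In view of these developments we claim no priority for the uniqueness statement contained in Theorem \ref{thm:main}. The contribution of this article is the estimate, with its optimal exponent and its explicit dependence on $\lambda$. We are not aware of a published estimate of this kind on general manifolds, and our proof does not rely on the works just cited.

The idea of the proof is as follows. If \eqref{eq:hyp} holds with a very small $\varepsilon$, then for each solution $v$ of the second equation the source $pv$ produces a wave $Wv$ for the first equation which essentially vanishes outside $M$. We study the Schwartz kernel of $W$. Scalar Carleman estimates show that, up to exponentially small errors, $Wv(x)$ only depends on $v$ near $x$. A Carleman estimate in both variables then shows that the kernel is concentrated within distance $1/\tau$ of the diagonal, whenever $1+\lambda\ll\tau\ll\log(\norm{p}_{L^2}/\varepsilon)$. For this we make the curvature negative by a conformal change, so that the distance function is convex near the diagonal. Finally, the moments of the kernel solve a system whose leading part is the conformal Killing operator, and this system forces the frequency of $p$ to be at least of order $\tau$.

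Several ingredients are borrowed from complex analysis. The estimate in two variables is modelled on H\"ormander's $L^2$ method \cite{Ho65}, and its use for families of weighted spaces of solutions on Berndtsson's work \cite{Be09}. The localization of $W$ is in the spirit of the cross theorems for separately analytic functions \cite{JP11}.

Section \ref{sec:prelim} sets up the argument and collects facts on Carleman weights. Section \ref{sec:carleman} proves the estimates near the diagonal. The results stated above are proved in Section \ref{sec:proof}, using the localization theorem which is established in Section \ref{sec:local}.

\section{Preliminaries on Carleman weights}\label{sec:prelim}

Let $\hM$ be the double of $M$, with a smooth extension of $g$. By attaching collars we obtain compact manifolds $M\Subset M_1\Subset M_2\Subset M_3$ in $\hM$, all with nonempty connected complement. A compact set $E\subset M_2^{\mathrm{int}}$ is called \emph{full} if $\hM\setminus E$ is connected. Intersections of full sets are full.

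Any finite subset of a connected open set $O\supset\hM\setminus M_3$ can be moved out of $M_3$ by a diffeomorphism which is the identity outside a compact subset of $O$. As in \cite{FI96}, we use this to remove critical points of Morse functions from $M_3$. In particular there is a smooth function without critical points in $M_3$.

\subsection{A reduction}
We will use the following well known computation twice.

\begin{lemma}\label{lem:conf}
Let $\beta$ be a smooth function with $d\beta\ne0$ on a compact set $E$. There is $C_0$ such that, for any smooth function $\psi$ on $\R$, the metric $e^{2\psi(\beta)}g$ has negative sectional curvature at those points of $E$ where $|\psi'|\ge C_0$ and $\psi''\ge C_0|\psi'|$.
\end{lemma}

\begin{proof}
Split $\nabla\beta$ into components $\nabla^\Pi\beta$ and $\nabla^\perp\beta$ tangent and normal to a two-plane $\Pi$. The new curvature of $\Pi$, multiplied by $e^{2\psi}$, equals
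\[
\sec_g(\Pi)-\psi'\tr_\Pi\nabla^2\beta-\psi''|\nabla^\Pi\beta|^2-(\psi')^2|\nabla^\perp\beta|^2 ,
\]
which is at most $C+C|\psi'|-C_0|\psi'|\,|\nabla\beta|^2$.
\end{proof}

Hence some metric $\tilde g=e^{2\psi}g$ is negatively curved on $M_3$. The substitution $u=e^{(n-2)\psi/2}\tilde u$ transforms $(-\Delta_g+q-\lambda^2)u=0$ into $(\Delta_{\tilde g}+\lambda^2e^{-2\psi}-\tilde q)\tilde u=0$, where $\tilde q-e^{-2\psi}q$ is a fixed smooth function. In \eqref{eq:hyp} it replaces $p$ by $e^{-2\psi}p$. From now on we write $g$ for $\tilde g$.

Suppose that Theorem \ref{thm:products} is false. Then for each positive integer $j$ it fails with $C=j^2$ for some $\lambda,q_1,q_2,p,\varepsilon$. Put $\tau=j(1+\lambda+N_s(p)^{1/s})$, normalize $p$, and extend $p$ and the potentials by zero. We obtain operators
\[
L_k=\Delta+\lambda^2\omega-q_k,\qquad k=1,2,
\]
where $\omega>0$ is a fixed smooth function and the $q_k$ are uniformly bounded. As $j\to\infty$ we have $\tau\to\infty$ and, by Sobolev embedding and interpolation,
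\begin{equation}\label{eq:seq}
\lambda=o(\tau),\qquad\norm{p}_{L^2}=1,\qquad\norm{p}_{L^\infty}\le C\tau^s,\qquad\norm{p}_{H^1(M)}=o(\tau).
\end{equation}
Moreover,
\begin{equation}\label{eq:small}
\Big|\int_Mp\,u_1u_2\Big|\le Ce^{-j\tau}\norm{u_1}_{H^1(M)}\norm{u_2}_{H^1(M)}\qquad\text{if }L_ku_k=0\text{ in }M.
\end{equation}
\emph{We will show that no such sequence exists.} The index $j$ is suppressed and is always large. Constants, sets and cutoff functions do not depend on it. Unmarked norms are $L^2$ norms, and $L$ stands for $L_1$ or $L_2$.

A sequence is \emph{moderate} if its norm is $O(e^{A\tau})$ for some $A$, and \emph{negligible} if its norm is $O(e^{-A\tau})$ for all $A$. For a moderate sequence of functions put
\[
h_u(x)=\lim_{r\to0}\ \limsup_{j\to\infty}\ \tau^{-1}\log\norm{u}_{L^2(B(x,r))}\in[-\infty,\infty).
\]
This function is upper semicontinuous and $h_{u+v}\le\max(h_u,h_v)$. If $\varphi$ is continuous and $E$ is compact, then $\limsup\tau^{-1}\log\norm{e^{\tau\varphi}u}_{L^2(E)}$ lies between the suprema of $h_u+\varphi$ over $E^{\mathrm{int}}$ and over $E$. Interior elliptic estimates for $L$ hold with constants polynomial in $\tau$. In particular $h_{\nabla u}\le\max(h_u,h_{Lu})$, and the local $C^1$ norm of $u$ is bounded by $\tau^C(\norm{u}_{L^2}+\norm{Lu}_{L^\infty})$, with norms over a slightly larger set. Functions defined only along a subsequence are set equal to zero for the other indices.

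\subsection{Carleman weights}
A smooth real function $\varphi$ is a \emph{Carleman weight} if $d\varphi\ne0$ and $\tr_\Pi\nabla^2\varphi>0$ for every two-plane $\Pi$ containing $\nabla\varphi$. This condition is conformally invariant. If $d\beta\neq0$ on a compact set, then $e^{C\beta}$ is a Carleman weight there for large $C$. We fix a Carleman weight $\varphi_0$ on $M_3$.

For a Carleman weight, the symbol $\ip{\xi+id\varphi,\xi+id\varphi}-(\lambda/\tau)^2\omega$ satisfies H\"ormander's bracket condition uniformly for small $\lambda/\tau$. The standard Carleman estimate (see \cite[Section 7.2]{Zw12}) therefore gives
\begin{equation}\label{eq:carleman}
\tau^{3/2}\norm{e^{\tau\varphi}u}\le C\norm{e^{\tau\varphi}Lu}
\end{equation}
for $u\in H^2$ supported in a fixed compact subset of the domain of $\varphi$. We call a function \emph{admissible} if it is locally the maximum of finitely many Carleman weights.

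\begin{lemma}\label{lem:max}
Let $\varphi$ be admissible.
\begin{enumerate}
\item[(a)] If $u$ and $Lu$ are moderate and $h_u+\varphi$ has a local maximum at $x$, then $h_u(x)\le h_{Lu}(x)$.
\item[(b)] If $U$ is open and relatively compact in the domain of $\varphi$, then $LR=F$ has a solution in $U$, linear in $F$, with $\norm{e^{-\tau\varphi}R}_{L^2(U)}\le e^{o(\tau)}\norm{e^{-\tau\varphi}F}_{L^2(U)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $h_u(x)$ is finite. Replace $\varphi$ by a Carleman weight touching it from below at $x$, and subtract a small multiple of $d(x,\cdot)^2$ so that the maximum is strict. Apply \eqref{eq:carleman} to $\chi u$, where $\chi=1$ near $x$ and $\chi$ has small support. If $h_{Lu}(x)<h_u(x)$, the right hand side has a smaller exponential growth rate than the left hand side, which is impossible.

(b) By duality it suffices to prove $\norm{e^{\tau\varphi}u}\le e^{o(\tau)}\norm{e^{\tau\varphi}Lu}$ for $u\in C_c^\infty(U)$. If this fails, there is a sequence with $\max(h_u+\varphi)=0$ and $h_{Lu}+\varphi<0$, contradicting (a).
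\end{proof}

Write $\cH(U)=\{v\in L^2(U):L_2v=0\}$ and $\cH=\cH(M_2^{\mathrm{int}})$.

\begin{lemma}\label{lem:runge}
Let $E$ be full.
\begin{enumerate}
\item[(a)] For each $y\in M_2\setminus E$ there is a Carleman weight on $M_3$ which is negative on $E$ and positive at $y$.
\item[(b)] Given an open set $U\supset E$ and $A>0$, there are a neighborhood $U'$ of $E$ and linear operators $\cR:\cH(U)\to\cH$ of moderate norm with $\norm{\cR v-v}_{L^2(U')}\le e^{-A\tau}\norm{v}_{L^2(U)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Modifying $\varphi_0$ away from $E$, we find a Morse function $\beta$ on $\hM$ with $\beta(y)>\max_E\beta$ and no critical points in $E\cup\{y\}$. Move its critical points out of $M_3$ within $\hM\setminus(E\cup\{y\})$, and subtract a constant from $e^{C\beta}$.

(b) Take $\chi\in C_c^\infty(U\cap M_2^{\mathrm{int}})$ with $\chi=1$ near $E$. A finite maximum of weights from (a) gives an admissible $\varphi$ which is negative on $E$ and positive on $\supp d\chi$. Solve $L_2R=[\Delta,\chi]v$ in $M_2^{\mathrm{int}}$ with the weight $t\varphi$, where $t$ is large, and put $\cR v=\chi v-R$.
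\end{proof}

\subsection{The operator $W$}
The next lemma is the only place where \eqref{eq:small} is used.

\begin{lemma}\label{lem:W}
There are Hilbert--Schmidt operators $W:\cH\to H^2(\hM)$, of moderate norm from $\cH$ to $L^2$, such that $Wv$ is supported in a fixed compact subset of $M_1^{\mathrm{int}}$ and the map $v\mapsto L_1Wv-pv$ has negligible norm from $\cH$ to $L^\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:carleman} the space $L_1H_0^2(M_1)$ is closed in $L^2(M_1)$. The orthogonal decomposition gives $pv=L_1w+e$ with $w\in H^2_0(M_1)$ and $L_1\bar e=0$. Let $\norm v\le1$. Since $\norm{e}^2=\int_M pv\bar e$, it follows from \eqref{eq:small} and interior estimates that $e$ is negligible. By \eqref{eq:carleman}, $w$ is moderate.

Let $y\in M_1\setminus M$ and take $\varphi$ from Lemma \ref{lem:runge}(a) with $E=M$. By Lemma \ref{lem:max}(a), a finite maximum of $h_w+t\varphi$ can only be attained in $M$. Letting $t\to\infty$ gives $h_w(y)=-\infty$. Put $Wv=\chi w$, where $\chi\in C_c^\infty(M_1^{\mathrm{int}})$ equals one near $M$. Then $L_1Wv-pv=[\Delta,\chi]w-\chi e$ is negligible in $L^\infty$. As the sequence $v$ was arbitrary, so is the operator norm. Finally $L_1W$ is bounded into $L^\infty$, hence Hilbert--Schmidt into $L^2$, and therefore $W$ is Hilbert--Schmidt into $H^2$.
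\end{proof}

\section{Carleman estimates near the diagonal}\label{sec:carleman}

\subsection{The weight}
Fix $r>0$ so small that the balls of radius $5r$ centered in $M_1$ are strongly convex coordinate balls in $M_2^{\mathrm{int}}$. In this section $x$ and $y$ lie in one such ball and $d=d(x,y)$. The subscripts $1$ and $2$ on operators and coefficients refer to the variables $x$ and $y$. We identify $T_x\hM$ and $T_y\hM$ by parallel transport, so that $\nu:=\nabla_2d=-\nabla_1d$, and $\perp$ denotes the component orthogonal to $\nu$. Put
\[
z=\tau\exp_x^{-1}y,\qquad\rho=(d^2+\tau^{-2})^{1/2},\qquad\hbar=(\tau\rho)^{-1}=(1+|z|^2)^{-1/2}.
\]
Our weight is
\[
\Phi(x,y)=\Theta(\tau d)+\tau d^2,\qquad\Theta''(t)=\kappa(1+t^2)^{-3/4},\quad\Theta(0)=\Theta'(0)=0,
\]
where the constant $\kappa\ge1$ is fixed in the proof of Lemma \ref{lem:one}. Note that $0\le\Phi\le C\tau$. With primes denoting derivatives in $d$, we have $\Phi'\asymp\tau^2\hbar d$ and $\Phi''\ge\tau^2\hbar^{3/2}$.

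Let $V=(V_1,V_2)$ be a complex tangent vector at $(x,y)$, and let $J$ be the Jacobi field with end values $V_1^\perp,V_2^\perp$. Since the curvature is negative, the second variation formula gives
\[
\nabla^2d(V,\bar V)\ge\int_0^d\big(|J'|^2+c|J|^2\big)\ge\frac cd|V_2^\perp-V_1^\perp|^2+cd\,|V_1^\perp|^2 .
\]
It follows that
\begin{equation}\label{eq:convex}
\nabla^2\Phi(V,\bar V)\ge c\tau^2\Big(\hbar^{3/2}|V_2-V_1|^2+\hbar|V_2^\perp-V_1^\perp|^2+\hbar d^2|V_1^\perp|^2\Big).
\end{equation}

To keep track of cancellations along the diagonal, let $Z_l=\partial_{x_l}+\partial_{y_l}$, and write $a\in S^m$ if $|Z^\alpha\partial_y^\gamma a|\le C_{\alpha\gamma}\rho^{m-|\gamma|}$ for all $\alpha,\gamma$. Then $\Phi\in\tau S^1$, $(\Phi')^2=|\nabla_k\Phi|^2\in\tau^2S^0$ and $\rho^m\in S^m$. Substituting $\partial_x=Z-\partial_y$ gives
\begin{equation}\label{eq:minus}
\Delta_1-\Delta_2=g^{lm}(x)(Z_lZ_m-2Z_l\partial_{y_m})+(g^{lm}(x)-g^{lm}(y))\partial_{y_l}\partial_{y_m}+\text{first order terms}.
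\end{equation}
Thus for $a\in S^m$ we have
\begin{equation}\label{eq:rules}
\Delta_ka\in S^{m-2},\qquad(\Delta_1-\Delta_2)a\in S^{m-1},\qquad|Va|\le C\rho^{m-1}(|V_2-V_1|+\rho|V_1|).
\end{equation}

The conjugated operators are
\[
P_k=e^\Phi(\Delta_k+\lambda^2\omega_k)e^{-\Phi}=A_k-B_k,\qquad P_k^*=A_k+B_k,
\]
where $A_k=\Delta_k+(\Phi')^2+\lambda^2\omega_k$ and $B_k=2\ip{\nabla_k\Phi,\nabla_k\,\cdot\,}+\Delta_k\Phi$.

\subsection{Estimates in one variable}
For a function $v$ of $y$, write $\norm v_x=\norm{e^{-\Phi(x,\cdot)}v}$, the norm being taken over the domain of $v$.

\begin{lemma}\label{lem:one}
The following hold uniformly for $x$ within distance $r$ of $M_1$.
\begin{enumerate}
\item[(a)] If $v\in\cH(B(x,r))$ and $\norm v_x\le1$, then $|v(x)|\le C\tau^{n/2}$. Moreover, there is $v'\in\cH(B(x,3r))$ with $\norm{v'}_x\le C$ and $\norm{v-v'}_{L^2(B(x,c))}\le e^{-c\tau}$.
\item[(b)] If $Q$ is a harmonic polynomial on $T_x\hM$ with bounded degree and coefficients, there is $v\in\cH(B(x,3r))$ with $\norm{v-\tau^{n/2}Q(z)}_x=o(1)$ and $v(x)=\tau^{n/2}(Q(0)+o(1))$.
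\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$. For $u\in C_c^\infty(B(x,3r))$, the usual commutator computation in $y$ gives
\[
\norm{P_2u}^2-\norm{P_2^*u}^2=\int8\nabla^2\Phi(\nabla u,\nabla\bar u)+\big(8\Phi''(\Phi')^2-2\Delta^2\Phi+4\lambda^2\ip{\nabla\Phi,\nabla\omega}\big)|u|^2 .
\]
With constants independent of $\kappa$, the integrand is at least
\[
c\kappa\tau^2\hbar^{3/2}|\nabla u|^2+\Big(c\kappa^2\hbar^2|z|^2(\kappa\tau^4\hbar^{3/2}+\tau^3)-C\kappa\tau^4\hbar^3-C\kappa\lambda^2\tau\Big)|u|^2 .
\]
On the ball $|z|\le1$, Rellich's theorem gives $\int|u|^2\le\int(\delta\tau^{-2}|\nabla u|^2+C_\delta|z|^2|u|^2)$ for any $\delta>0$. Choose $\delta$ small and then fix $\kappa$ large. Since $\lambda=o(\tau)$ and $q_2$ is bounded,
\begin{equation}\label{eq:one}
\int(\tau^4\hbar^{3/2}+\tau^3)|u|^2\le C\norm{(P_2-q_2)u}^2 .
\end{equation}
By duality, $L_2R=F$ has a solution in $B(x,3r)$ with $\norm R_x\le C\norm{(\tau^4\hbar^{3/2}+\tau^3)^{-1/2}F}_x$. The same proof works for $\tilde\Phi=\Phi-\tau\zeta(d)$, where $\zeta\ge0$ is a fixed function which is small in $C^4$, vanishes for $d\ge r/4$ and is a positive constant near $0$.

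(a) The bound for $v(x)$ is the interior estimate on $B(x,1/\tau)$. Take $\chi\in C_c^\infty(B(x,r/2))$ with $\chi=1$ on $B(x,r/4)$. Caccioppoli's inequality gives $\norm{[\Delta,\chi]v}_x\le C\tau$. Solve $L_2R=[\Delta,\chi]v$ with the weight $\tilde\Phi$, so that $\norm{e^{-\tilde\Phi}R}\le C\tau^{-1/2}$, and put $v'=\chi v-R$. The claim follows because $\tilde\Phi\le\Phi$ everywhere and $\tilde\Phi\le-c\tau$ near $x$.

(b) In normal coordinates one sees that $|L_2Q(z)|\le C(1+\lambda^2)\hbar^{-C}$. Hence $L_2R=\tau^{n/2}L_2Q(z)$ has a solution with $\norm R_x\le C(1+\lambda^2)\tau^{-2}=o(1)$. The interior estimate gives $R(x)=o(\tau^{n/2})$. Put $v=\tau^{n/2}Q(z)-R$.
\end{proof}

\subsection{The estimate in two variables}
Let $X$ and $Y$ be concentric balls of radii $r$ and $2r$ centered in $M_1$. Consider functions
\begin{equation}\label{eq:gauge}
f_1\in H_0^2(X;L^2(Y)),\qquad f_2\in L^2(X;H_0^2(Y)),\qquad e^{\Phi}\bar f_1(x,\cdot)\in\cH(Y)\text{ for a.e. }x.
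\end{equation}
Put $G=(P_1-q_1)f_1+(P_2-q_2)f_2$, $f_+=f_1+f_2$, $V_k=\nabla_kf_k-f_k\nabla_k\Phi$, and
\[
\sv=|V_2-V_1|+\rho|V_1|,\qquad\sff=\tau(|f_+|+\rho|f_1|).
\]
With integrals over $X\times Y$, define
\begin{gather*}
\cE=\tau^2\int\hbar^{3/2}(\sv^2+\sff^2),\qquad\cZ=\tau^2\int\hbar^2\sff^2,\qquad\cC=\int\nabla^2\Phi(V,\bar V),\\
\cT=\norm{P_1^*f_1}^2+\norm{P_2^*f_2}^2,\qquad\cN=\cE+\cC+\cT+\norm G^2 .
\end{gather*}
The term $\cZ$ contains no derivatives and has a higher power of $\hbar$ than $\cE$. It will play the role of a compact error.

\begin{proposition}\label{prop:two}
If \eqref{eq:gauge} holds, then $\cN\le C(\norm G^2+\cZ)$. Moreover,
\begin{equation}\label{eq:easy}
\norm{\nabla_kf_k}^2+\tau^2\norm{f_k}^2\le C(\cN\cZ)^{1/2},\qquad\norm{P_kf_k}^2\le C\tau^2\cN .
\end{equation}
\end{proposition}

\begin{proof}
We write $\cO$ for any quantity bounded in absolute value by $C(\cN\cZ)^{1/2}+o(1)\cN$. Note that $\tau^2\norm{f_k}^2\le C\cZ$ and $\cZ=\cO$. For the first claim it is enough to prove $\cN\le C\norm G^2+\cO$.

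\emph{Step 1: identities.} For a real smooth function $a$, integration by parts gives
\begin{equation}\label{eq:energy}
\int a|\nabla_kf_k|^2=\int\big(a(\Phi')^2+a\lambda^2\omega_k+a_k\big)|f_k|^2-\re\int a(P_k^*f_k)\bar f_k,
\end{equation}
where $a_k=\frac12\Delta_ka-\ip{\nabla_k\Phi,\nabla_ka}$. Taking $a=1$ proves the first part of \eqref{eq:easy}.

Next let $\phi=2\Phi$ and $c_k=\Delta_k\phi+|\nabla_k\phi|^2$. A direct computation gives
\begin{align*}
[e^{-\phi}\Delta_ke^\phi,\Delta_l]u={}&-4e^{-\phi}\dv_k\big(e^\phi(\nabla_k\nabla_l\phi)\nabla_lu\big)-(\Delta_lc_k)u\\
&+2\ip{\nabla_l\Delta_k\phi,\nabla_lu}-2\ip{\nabla_k\Delta_l\phi,\nabla_ku}.
\end{align*}
For $k=l$ the curvature terms are accounted for by $\dv\nabla^2\phi=\nabla\Delta\phi+\mathrm{Ric}\,\nabla\phi$. Take $u=e^{-\Phi}f_l$, multiply by $e^\Phi\bar f_k$, and integrate the first and last terms by parts. For test functions $f_1,f_2$ this yields
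\begin{equation}\label{eq:comm}
\begin{aligned}
([P_k^*,P_l]f_l,f_k)=\int\ &8\nabla^2\Phi(V_l,\bar V_k)+4(V_l\Delta_k\Phi)\bar f_k+4f_l(\bar V_k\Delta_l\Phi)\\
&+e_{kl}f_l\bar f_k+\delta_{kl}\ell_k|f_k|^2,
\end{aligned}
\end{equation}
where
\[
e_{kl}=2\Delta_k\Delta_l\Phi-4\Delta_l\big((\Phi')^2\big)+8\ip{\nabla_k\Phi,\nabla_k\Delta_l\Phi},\qquad\ell_k=4\lambda^2\ip{\nabla_k\Phi,\nabla\omega_k}.
\]
The right hand side of \eqref{eq:comm}, which we call $I_{kl}$, differentiates $f_1$ only in $x$ and $f_2$ only in $y$. By density, $\norm{P_kf_k}^2=\norm{P_k^*f_k}^2+I_{kk}$ in the function spaces of \eqref{eq:gauge}. Apply this to $bf_k$, where $b$ is a power of $\hbar$. Since $|I_{kk}|\le C\tau^2\int\hbar(|\nabla_kf_k|^2+\tau^2|f_k|^2)$ and $2B_k=P_k^*-P_k$, we get
\begin{equation}\label{eq:scalar}
\norm{bP_kf_k}^2+\norm{bB_kf_k}^2\le C\norm{bP_k^*f_k}^2+C\tau^2\int b^2\hbar\big(|\nabla_kf_k|^2+\tau^2|f_k|^2\big).
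\end{equation}
Taking $b=1$ proves the second part of \eqref{eq:easy}.

\emph{Step 2: the square of $G$.} By \eqref{eq:gauge}, $f_1(x,\cdot)$ is orthogonal to $(P_2-q_2)H_0^2(Y)$. Also $q_1$ commutes with $P_2$, and $q_2$ with $P_1^*$. Hence, first for test functions $f_2$ and then by density,
\[
\big((P_1-q_1)f_1,(P_2-q_2)f_2\big)=(f_1,[P_1^*,P_2]f_2)=I_{21}.
\]
By \eqref{eq:easy} we have $\norm{(P_k-q_k)f_k}^2=\norm{P_kf_k}^2+\cO$. Therefore $\norm G^2=\cT+\sum_{k,l}I_{kl}+\cO$.

At a given point, freeze the coefficients in $\Delta_f=f_1\Delta_1+f_2\Delta_2=f_+\Delta_2+f_1(\Delta_1-\Delta_2)$. Summed over $k,l$, the three middle terms in \eqref{eq:comm} equal
\[
8\re V\Delta_{\bar f}\Phi+2\Delta_{\bar f}\Delta_f\Phi-4\bar f_+\Delta_f\big((\Phi')^2\big)+8\tilde V\Delta_f\Phi,\qquad\tilde V=\Phi'\,(-\bar f_1\nu,\bar f_2\nu).
\]
By \eqref{eq:rules} this is $O(\rho^{-2}(\sv+\sff)\sff)$, and its integral is $\cO$. We have shown that
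\begin{equation}\label{eq:square}
\norm G^2=\cT+8\,\cC+\mathcal L+\cO,\qquad\mathcal L=\int\ell_1|f_1|^2+\ell_2|f_2|^2 .
\end{equation}

\emph{Step 3: the bound for $f_+$.} Let
\[
H=B_1f_1+B_2f_2=\tfrac12(P_1^*f_1+P_2^*f_2-G-q_1f_1-q_2f_2),
\]
so that $\norm H^2\le C(\cT+\norm G^2+\cZ)$. Put $U=\nabla_2f_2-\nabla_1f_1=V_2-V_1+\Phi'f_+\nu$. Then
\begin{equation}\label{eq:H}
\begin{aligned}
H-f_1(\Delta_1-\Delta_2)\Phi&=2\Phi'\ip{\nu,U}+(\Delta_2\Phi)f_+\\
&=2\Phi'\ip{\nu,V_2-V_1}+\big(2(\Phi')^2+\Delta_2\Phi\big)f_+ .
\end{aligned}
\end{equation}
Here $|(\Delta_1-\Delta_2)\Phi|\le C\tau$ and $2(\Phi')^2+\Delta_2\Phi\ge c\tau^2$. Together with \eqref{eq:convex}, this gives
\begin{equation}\label{eq:plus}
\tau^2\int\hbar^{3/2}\big(|V_2-V_1|^2+\tau^2|f_+|^2\big)\le C(\cC+\cT+\norm G^2)+\cO .
\end{equation}

\emph{Step 4: the bound for $f_1$.} We claim that
\begin{equation}\label{eq:f1}
\int\hbar^{-1}\big(|\nabla_1f_1|^2+\tau^2|f_1|^2\big)\le C\cC+\cO .
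\end{equation}
The region $|z|\le1$ contributes $\cO$ by \eqref{eq:easy}. In the region $|z|\ge1$ we have $\Phi'\asymp\tau$ and
\[
\hbar^{-1}|\nabla_1f_1|^2\le C\tau^2\hbar d^2|V_1^\perp|^2+C\tau^{-2}\hbar^{-1}|B_1f_1|^2+C\tau^2|f_1|^2 .
\]
The first term is controlled by \eqref{eq:convex}. The second contributes $\cO$, by \eqref{eq:scalar} with $b=\hbar^{-1/2}\le C\tau^{1/2}$ and \eqref{eq:easy}. This bounds the gradient term in \eqref{eq:f1}. The other term is then bounded by \eqref{eq:energy} with $a=\hbar^{-1}$, for which $|a|\le C\tau$ and $|a_1|\le C\tau^2$.

Since $\tau\rho=\hbar^{-1}$, the estimates \eqref{eq:square}, \eqref{eq:plus} and \eqref{eq:f1} give $\cN\le C(\norm G^2+|\mathcal L|)+\cO$.

\emph{Step 5: the frequency term.} It remains to prove $|\mathcal L|\le C\mu\cN$, where $\mu=\lambda^2/\tau^2=o(1)$. Since $|\ell_1+\ell_2|\le C\lambda^2\tau d\le C\mu\tau^2\hbar^{-1}$, by \eqref{eq:f1} we may replace $\mathcal L$ by $\int\ell_2(|f_2|^2-|f_1|^2)$. Choose
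\[
a=\frac{\ell_2}{(\Phi')^2+\lambda^2\omega_2+\tau^2\hbar}\in\mu\tau S^0 .
\]
Subtracting the identities \eqref{eq:energy} for $k=1$ and $k=2$ gives
\begin{align*}
\int\ell_2(|f_2|^2-|f_1|^2)={}&\int a\big(|\nabla_2f_2|^2-|\nabla_1f_1|^2\big)+\int(a\tau^2\hbar-a_2)(|f_2|^2-|f_1|^2)\\
&+\int\big(a\lambda^2(\omega_1-\omega_2)+a_1-a_2\big)|f_1|^2\\
&+\re\int a\big((P_2^*f_2)\bar f_2-(P_1^*f_1)\bar f_1\big).
\end{align*}
By \eqref{eq:rules} we have $|a\tau^2\hbar-a_2|\le C\mu\tau^2\rho^{-1}$ and $|a_1-a_2|\le C\mu\tau^2$. Also $\big||f_2|^2-|f_1|^2\big|\le C\tau^{-2}\rho^{-1}\sff^2$. Using \eqref{eq:f1} again, we see that the last three integrals are $O(\mu\cN)$. The first one is bounded by
\[
C\mu\tau\int\big(|U|^2+|U||\nabla_1f_1|\big)\le C\mu\int\big(\tau^2\hbar|U|^2+\hbar^{-1}|\nabla_1f_1|^2\big).
\]
For $|z|\le1$ we have $|U|\le C(\sv+\sff)$. For $|z|\ge1$, \eqref{eq:H} gives $|U|\le|V_2^\perp-V_1^\perp|+C\tau^{-1}|H|+C\hbar\sff$. Hence $\tau^2\int\hbar|U|^2\le C\cN$ by \eqref{eq:convex}, and the proof is complete.
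\end{proof}

\section{Proofs of the main results}\label{sec:proof}

We continue with the sequence satisfying \eqref{eq:seq} and \eqref{eq:small}. Theorem \ref{thm:local} below states that $h_{Wv}\le h_v$ for every moderate $v\in\cH$. It has the following uniform consequence. Given $A$ and a small $c>0$, for all large $j$, all $x\in M_1$ and all $v\in\cH$ with $\norm v\le e^{A\tau}$,
\begin{equation}\label{eq:local}
\norm{v}_{L^2(B(x,c))}\le e^{-c\tau}\quad\Longrightarrow\quad|Wv(x)|+|\nabla Wv(x)|\le e^{-c\tau/2}.
\end{equation}
Indeed, along a subsequence of counterexamples the points $x$ would converge to a point where $h_{Wv}\le h_v\le-c$, and interior estimates would give a contradiction.

\subsection{The kernel of $W$}
Cover $M_1$ by finitely many balls $X_i=B(x_i,r)$ with $x_i\in M_1$, and put $Y_i=B(x_i,2r)$. Choose $\chi_i\in C_c^\infty(X_i)$ with $\sum\chi_i=1$ near $M_1$. Let $\cR_i:\cH(Y_i)\to\cH$ be given by Lemma \ref{lem:runge}(b), with $E=\overline B(x_i,3r/2)$ and $A>1+\sup\Phi/\tau$.

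The Hilbert--Schmidt operator $\chi_iW\cR_i$ has a kernel in $H_0^2(X_i;L^2(Y_i))$. Multiply this kernel by $e^\Phi$, and for each $x$ project it orthogonally onto $e^{-\Phi(x,\cdot)}\overline{\cH(Y_i)}$, where the bar denotes complex conjugation. The projections depend smoothly on $x$. We obtain $f_1^i$ as in \eqref{eq:gauge} such that
\[
\chi_i(x)\,W\cR_iv(x)=\int e^{-\Phi}f_1^i(x,y)v(y)\,dy,\qquad v\in\cH(Y_i),
\]
where $dy$ is the Riemannian measure. The orthogonal complement of $e^{-\Phi}\overline{\cH(Y_i)}$ is $(P_2-q_2)H_0^2(Y_i)$. Thus there is $f_2^i\in L^2(X_i;H^2_0(Y_i))$ such that
\[
G^i=(P_1-q_1)f_1^i+(P_2-q_2)f_2^i\quad\text{satisfies}\quad e^\Phi\overline{G^i}(x,\cdot)\in\cH(Y_i).
\]
Put $F_k^i=e^{-\Phi}f_k^i$ and $F_+^i=F_1^i+F_2^i$, extended by zero, and $F_1=\sum_iF_1^i$. All these functions vanish for $x\notin M_1$, and in $X_i\times Y_i$ we have
\begin{equation}\label{eq:kernel}
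L_1F_1^i+L_2F_2^i=e^{-\Phi}G^i .
\end{equation}

Let $x\in X_i\cap M_1$ and $v\in\cH(Y_i)$ with $\norm v_x\le1$. Take $v'$ from Lemma \ref{lem:one}(a); if $v$ is already defined and has bounded norm on $B(x,3r)$, we may take $v'=v$. Whenever $x\in X_l$, we can apply \eqref{eq:local} to $\cR_iv-\cR_lv'$. So, up to $O(e^{-c\tau})$, the value and gradient of $W\cR_iv$ at $x$ agree with those of $\sum_l\chi_lW\cR_lv'=\int F_1v'\,dy$. By Lemma \ref{lem:W},
\begin{equation}\label{eq:source}
\begin{aligned}
\int e^{-\Phi}G^iv\,dy&=L_1(\chi_iW\cR_iv)(x)\\
&=\chi_i(x)p(x)v(x)+\int([\Delta_1,\chi_i]F_1)v'\,dy+O(e^{-c\tau}).
\end{aligned}
\end{equation}
The supremum over $v$ of the absolute value of the left hand side is $\norm{G^i(x,\cdot)}$. Hence Lemma \ref{lem:one}(a) and \eqref{eq:easy} give $\norm{G^i}^2\le C\tau^n+C\sum_l(\cN^l\cZ^l)^{1/2}$. Define $\sE>0$ by
\[
\sE^2=\tau^n+\sum_i\cN^i .
\]
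Proposition \ref{prop:two} now gives $\sE^2\le C\tau^n+C\sum\cZ^i$. The region $|z|\ge T$ contributes at most $T^{-1/2}\cN^i$ to $\cZ^i$. For a fixed large $T$ we conclude that
\begin{equation}\label{eq:fredholm}
\sE^2\le C\tau^n+C\sum_i\int_{|z|\le T}\big(\tau^4|f_+^i|^2+\tau^2|f_1^i|^2\big).
\end{equation}
We will show that both terms on the right are $o(\sE^2)$.

\subsection{Moments}
For a function $a(x,y)$ define the following functions of $x$:
\[
m^i[a]=\frac{\tau^{1+n/2}}{\sE}\int F_1^ia\,dy,\quad m_+^i[a]=\frac{\tau^{2+n/2}}{\sE}\int F_+^ia\,dy,\quad m_G^i[a]=\frac{\tau^{n/2}}{\sE}\int e^{-\Phi}G^ia\,dy .
\]
We omit the index $i$ in this subsection. Testing \eqref{eq:kernel} with a smooth function $a$ gives
\begin{equation}\label{eq:tested}
\tau^{-1}\Delta m[a]-2\dv m[\tau^{-1}\nabla_1a]+m[\tau^{-1}(L_1-L_2)a]+m_+[\tau^{-2}L_2a]=m_G[a].
\end{equation}
Put $\norm m_\tau=\norm m_{H^1}+\tau^{-1}\norm{\Delta m}$ and
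\[
[a]_l=\max_{|\alpha|+|\gamma|\le l}\ \sup_x\ \tau^{n/2}\norm{\hbar^{-1-l}Z^\alpha(\tau^{-1}\partial_y)^\gamma a(x,\cdot)}_x .
\]
Then
\begin{equation}\label{eq:bounds}
\norm{m[a]}+\norm{m_+[a]}+\norm{m_G[a]}\le C[a]_0,\quad\norm{m[a]}_{H^1}\le C[a]_1,\quad\norm{m[a]}_\tau\le C[a]_2 .
\end{equation}
The first bound follows from the definition of $\sE$. For the second, integration by parts in $y$ gives
\[
\partial_{x_l}\int F_1a\,dy=\int(\partial_{x_l}F_1-\partial_{y_l}F_2)a+F_1Z_la-F_+\partial_{y_l}a+O(|F_2a|)\,dy,
\]
and $|\partial_{x_l}F_1-\partial_{y_l}F_2|\le Ce^{-\Phi}\sv$. The third bound follows from the first two, \eqref{eq:tested} and \eqref{eq:minus}.

Now let $a=\vartheta(x,z)$, where $\vartheta$ is a fixed smooth function on the tangent bundle whose derivatives grow at most polynomially in $z$. Then $[a]_l\le C_l$. Let $e_l$ be an orthonormal frame, let $\nabla_{e_l}\vartheta$ be the horizontal derivative, and put $(\nabla_{e_l}m)[\vartheta]=e_l(m[\vartheta])-m[\nabla_{e_l}\vartheta]$. In normal coordinates centered at a given point, $\exp_x^{-1}y$ equals $y-x$ up to terms of third order. Therefore
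\[
\tau^{-1}\nabla_1a\equiv-\nabla_z\vartheta,\qquad\tau^{-1}(\Delta_1-\Delta_2)a\equiv-2\sum_l\ip{\nabla_{e_l}\nabla_z\vartheta,e_l},\qquad\tau^{-2}\Delta_2a\equiv\Delta_z\vartheta,
\]
modulo terms whose norms $[\,\cdot\,]_1$ are $O(\tau^{-1})$. The terms of order zero in $L_k$ contribute $O((1+\lambda^2)\tau^{-2}+\tau^{-1})$ to \eqref{eq:tested}, since $\omega_1-\omega_2=O(d)$. We obtain
\begin{equation}\label{eq:moment}
\tau^{-1}\Delta m[\vartheta]+2\sum_l(\nabla_{e_l}m)[\partial_{z_l}\vartheta]+m_+[\Delta_z\vartheta]=m_G[\vartheta]+o(1)\quad\text{in }L^2 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:products}}
Let $Q(x,z)$ be a harmonic polynomial in $z$, homogeneous of degree $k$, with coefficients smooth in $x$. We regard $Q$ as a trace free symmetric $k$-tensor field. Define trace free tensor fields $m_k^i$ by $m^i[Q]=\ip{m_k^i,Q}$, and put $m=\sum m^i$ and $m_k=\sum m_k^i$. These fields are supported in $M_1$ and bounded in $H^1$.

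Insert in \eqref{eq:source} the solution given by Lemma \ref{lem:one}(b). By \eqref{eq:easy} we may then replace this solution by $\tau^{n/2}Q$, with an error $o(\sE)$ in $L^2$. Writing $\int(\nabla_1F_1)Q\,dy=\nabla\int F_1Q\,dy-\int F_1\nabla_1Q\,dy$ and using \eqref{eq:bounds}, we find
\begin{equation}\label{eq:mG}
m_G^i[Q]=\frac{\tau^{n/2}}{\sE}\chi_i\,p\,Q(\cdot,0)+2m\big[\ip{\nabla\chi_i,\nabla_zQ}\big]+o(1)\quad\text{in }L^2 .
\end{equation}
The second term on the right disappears when we sum over $i$.

\emph{Step 1: $\tau^n=o(\sE^2)$.} Taking $Q=1$ in \eqref{eq:moment} and \eqref{eq:mG} gives
\[
\tau^{n/2}\sE^{-1}p=\tau^{-1}\Delta m_0+o(1)\quad\text{in }L^2 .
\]
By \eqref{eq:seq}, the function $\bar p|_M$ has an extension $\tilde p$ with $\norm{\tilde p}\le C$ and $\norm{\tilde p}_{H^1}=o(\tau)$. Multiplying by $\tilde p$ and integrating gives $\tau^{n/2}\sE^{-1}\le\tau^{-1}\norm{m_0}_{H^1}\norm{\tilde p}_{H^1}+o(1)=o(1)$.

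\emph{Step 2: harmonic moments.} Let $\mathsf D$ be the trace free part of the symmetrized covariant derivative. On trace free symmetric tensor fields of any order, $\mathsf D$ has injective principal symbol, and on a connected manifold a field in its kernel which vanishes on a hypersurface is zero \cite{DS11}. Hence $\norm u_{H^1}\le C\norm{\mathsf Du}$ for such fields supported in $M_1$. By Step 1, summing \eqref{eq:moment} over $i$ gives, with $m_{-1}=0$,
\begin{equation}\label{eq:system}
-\tau^{-1}\nabla^*\nabla m_k+2k\,\mathsf Dm_{k-1}=o(1)\quad\text{in }L^2,\qquad k\ge0 .
\end{equation}
In particular $\tau^{-1}\norm{m_0}_{H^2}\to0$. Suppose that $\tau^{-1}\norm{m_{k-1}}_{H^2}\to0$. Pairing \eqref{eq:system} with $\mathsf Dm_{k-1}$ gives
\[
\norm{\mathsf Dm_{k-1}}^2\le C\norm{m_k}_{H^1}\,\tau^{-1}\norm{m_{k-1}}_{H^2}+o(1)=o(1),
\]
and then \eqref{eq:system} gives $\tau^{-1}\norm{m_k}_{H^2}\to0$. By induction, $m_k\to0$ in $H^1$ for every $k$.

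Now \eqref{eq:mG} shows that $m_G^i[Q]\to0$ for each $i$. So the $m_k^i$ also satisfy \eqref{eq:system}, and the same induction shows that
\begin{equation}\label{eq:vanish}
\norm{m^i[\vartheta]}_\tau+\norm{m_G^i[\vartheta]}\to0
\end{equation}
whenever $\vartheta$ is a harmonic polynomial.

\emph{Step 3: all moments.} Fix $i$, and use an orthonormal frame over $X_i$ to regard $z$ as a point of $\R^n$. Let $\mathcal X$ be the completion of $C_c^\infty(\R^n)$ in the norm $\sum_{|\alpha|\le2}\norm{e^{-\Theta(|z|)}(1+|z|)^5\partial^\alpha\vartheta}$. This space contains the polynomials, and $[\vartheta(z)]_2\le C\norm\vartheta_{\mathcal X}$. By \eqref{eq:bounds}, the functions satisfying \eqref{eq:vanish} form a closed subspace $\mathcal X_0$ of $\mathcal X$.

We claim that $e^{2\Theta}\Delta_z\psi\in\mathcal X_0$ for real $\psi\in C_c^\infty(\R^n)$. Both $e^{2\Phi}\overline{F_1^i}$ and $e^\Phi\overline{G^i}$ are annihilated by $L_2$. Hence $m^i[a]=m_G^i[a]=0$ for
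\[
a=\tau^{-2}e^{2\Phi}\,\overline{L_2\psi(z)}=e^{2\Theta}\Delta_z\psi+a'+a'',\qquad a''=-\tau^{-2}\bar q_2(y)e^{2\Phi}\psi(z),
\]
where $[a']_2=o(1)$. Clearly $[a'']_0=O(\tau^{-2})$. Differentiating under the integral sign at fixed $y$ and using \eqref{eq:easy}, we also get $\norm{m^i[a'']}_\tau=O(\tau^{-1})$. This proves the claim.

A continuous functional on $\mathcal X$ which annihilates $\mathcal X_0$ is therefore a distribution $e^{-2\Theta}u$ with $u$ harmonic in $\R^n$. Test it with homogeneous harmonic polynomials multiplied by expanding radial cutoffs. By Step 2 all homogeneous parts of $u$ vanish. Thus $\mathcal X_0=\mathcal X$. Now \eqref{eq:moment} gives $m_+^i[\Delta_z\vartheta]\to0$ whenever the derivatives of $\vartheta(z)$ grow polynomially. Taking Newtonian potentials for $\vartheta$, we conclude that
\begin{equation}\label{eq:all}
\norm{m^i[\psi]}+\norm{m_+^i[\psi]}\to0\qquad\text{for all }\psi\in C_c^\infty(\R^n).
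\end{equation}

\emph{Step 4: the contradiction.} We have $P_2^*f_1^i=\bar q_2f_1^i$ and $\norm{P_2^*f_2^i}\le\sE$. By interior estimates at scale $1/\tau$, the functions $\tau F_1^i$ and $\tau^2F_+^i$ and their first derivatives in $z$ are $O(\sE)$ in $L^2(\{|z|\le T\},dx\,dy)$. By Rellich's theorem, for each $\delta>0$ there are finitely many $\psi_l\in C_c^\infty(\{|z|<T\})$ such that
\[
\norm u_{L^2(|z|<T)}\le\delta\norm u_{H^1(|z|<T)}+\sum_l\Big|\int u\psi_l\,dz\Big| .
\]
Apply this for each $x$, integrate, and use \eqref{eq:all} together with $dy=\tau^{-n}(1+o(1))\,dz$. It follows that the integrals in \eqref{eq:fredholm} are $o(\sE^2)$. By Step 1, \eqref{eq:fredholm} becomes $\sE^2\le o(\sE^2)$. This contradiction proves Theorem \ref{thm:products}. \qed

\subsection{Proofs of Theorem \ref{thm:main} and its corollaries}
We return to the original metric. If $u_1$ and $u_2$ solve the equations with potentials $q+p$ and $q$, then
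\[
\int_Mp\,u_1u_2\,dV_g=\ip{(\Lambda_{q+p}^\lambda-\Lambda_q^\lambda)u_1,u_2}_{\partial M},
\]
where the pairing is bilinear. So \eqref{eq:hyp} holds with $\varepsilon=C\norm{\Lambda_{q+p}^\lambda-\Lambda_q^\lambda}_*$, and Theorem \ref{thm:main} follows.

Let $t\ge1+\lambda$. If $N_s(p)\le t^s$, then $\norm p\le e^{2Ct}\varepsilon$ by \eqref{eq:main}. Otherwise $\norm p\le t^{-s}\norm p_{H^s}$. The choice $t=1+\lambda+|\log\varepsilon|/(4C)$ proves Corollary \ref{cor:log}.

For Corollary \ref{cor:holder} take $s=2n$, so that $\norm p_{H^s}^2\le C\sum(1+\mu_l)^{2s}|c_l|^2$ by elliptic regularity. In case (a), Weyl's law gives $N_s(p)^{1/s}\le Cm^{1/n}$. In case (b), splitting the sum at $\mu_l=2\delta^{-1}\log(B/\norm p)$ gives $N_s(p)^{1/s}\le C+C\log(B/\norm p)$. Then \eqref{eq:main} yields $\norm p^{1+C}\le Ce^{C\lambda}\varepsilon$. \qed

\begin{remark}\label{rem:sharp}
Optimality is shown by the example of Mandache \cite{Ma01}. Let $M$ be the Euclidean unit ball and $\lambda=q=0$. Let $\theta$ be the polar angle in the $(x_1,x_2)$-plane and $p=\delta\chi e^{im\theta}$, where $\chi\neq0$ is smooth, independent of $\theta$ and supported in $\{|x|<1/2,\ (x_1,x_2)\ne0\}$. Then $N_s(p)^{1/s}\asymp m$. For small $\delta$, each term in the Born series for $\Lambda_p^0-\Lambda_0^0$ raises the angular momentum by at least $m$. So the block between spherical harmonics of degrees $l$ and $l'$ vanishes unless $l+l'\ge m$, and it always has norm $O(\delta2^{-l-l'})$. Thus $\norm{\Lambda_p^0-\Lambda_0^0}_*\le C\delta2^{-m/2}$. This shows that the exponential growth in \eqref{eq:main} is necessary. Taking $\delta=cm^{-s}$ shows that the exponent in Corollary \ref{cor:log} cannot be increased. For Theorem \ref{thm:main} one may also use the real potential $\re p$ with $\delta\le2^{-m}$.
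\end{remark}

\section{Locality of the operator $W$}\label{sec:local}

It remains to prove the following result. Only Section \ref{sec:prelim} is used in the proof.

\begin{theorem}\label{thm:local}
For every moderate $v\in\cH$ one has $h_{Wv}\le h_v$ in $M_2^{\mathrm{int}}$.
\end{theorem}

We say that a compact set $E\subset M_2^{\mathrm{int}}$ \emph{carries} a point $x$ if
\[
h_{Wv}(x)\le\max_Eh_v\qquad\text{for all moderate }v\in\cH,
\]
and that $x$ is \emph{local} if $\{x\}$ carries $x$. Since $v$ may be multiplied by $e^{a\tau}$, it suffices to check that $h_v<0$ on $E$ implies $h_{Wv}(x)\le0$. By upper semicontinuity, a decreasing intersection of sets carrying $x$ also carries $x$. Lemma \ref{lem:W} and \eqref{eq:seq} give
\begin{equation}\label{eq:LW}
h_{L_1Wv}\le h_v .
\end{equation}
We first record two ways of making a carrier smaller.

\begin{lemma}\label{lem:intersect}
If $E_1,\dots,E_m$ carry $x$ and all the unions $E_i\cup E_l$ with $i\ne l$ are full, then $\bigcap E_i$ carries $x$.
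\end{lemma}

\begin{proof}
Since intersections of full sets are full, by induction we may take $m=2$. Suppose that $h_v<0$ on $E_1\cap E_2$, hence on an open neighborhood $O$ of this set. Choose $\chi$ equal to $0$ near $E_1\setminus O$ and to $1$ near $E_2\setminus O$. Then $h_{[\Delta,\chi]v}<0$ on $E_1\cup E_2$. Lemma \ref{lem:max}(b), with a small multiple of $\varphi_0$ as the weight, gives a solution of $L_2R=[\Delta,\chi]v$ near $E_1\cup E_2$ with $h_R<0$. The solution $v_1=\chi v-R$ satisfies $h_{v_1}<0$ on $E_1$ and $h_{v-v_1}<0$ on $E_2$. By Lemma \ref{lem:runge}(b) there is a moderate element of $\cH$ with the same two properties. Hence $h_{Wv}(x)<0$.
\end{proof}

\begin{lemma}\label{lem:peel}
Let $E$ be full, let $\varphi$ be admissible near $E$, and let $c\in\R$. Suppose that for all $t>0$ and all moderate $v\in\cH$, the inequality $h_v\le t\varphi$ on $E$ implies $h_{Wv}(x)\le tc$. Then $E\cap\{\varphi\le c\}$ carries $x$.
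\end{lemma}

\begin{proof}
We may take $c=0$. Let $h_v<0$ on $E\cap\{\varphi\le0\}$. Then $h_v<-\delta$ on $E\cap\{\varphi\le2\delta\}$ for some $\delta>0$. Near $E$ choose a smooth $\chi$ which equals one near $\{\varphi\le\delta\}$ and is supported in $\{\varphi<2\delta\}$. For each $t>0$, Lemma \ref{lem:max}(b) gives a solution of $L_2R_t=[\Delta,\chi]v$ near $E$ with $h_{R_t}\le t(\varphi-\delta)$. Put $v_t=\chi v-R_t$. On $E$ we have
\[
h_{v_t}\le t\varphi\ \text{ for small }t,\qquad h_{v-v_t}\le t\varphi\ \text{ for large }t,
\]
and $h_{v_t-v_{t'}}\le t\varphi$ if $t'/t$ lies in a fixed small neighborhood of $1$. So near $E$ the function $v$ is a finite sum of solutions $u_l$ with $h_{u_l}\le t_l\varphi$ on $E$. Approximate all but one of them by Lemma \ref{lem:runge}(b), and add the errors to the remaining one. This gives a decomposition of the same kind in $\cH$, and therefore $h_{Wv}(x)\le0$.
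\end{proof}

Assume that Theorem \ref{thm:local} is false. Let $K_0\subset M_1$ be the closure of the set of points which are not local. Let $K$ be the complement of the component of $\hM\setminus K_0$ containing $\hM\setminus M_1$. Then $K$ is full, $\partial K\subset K_0$, and all points outside $K$ are local. Let $x_0$ minimize $\varphi_0$ on $K$, so that $x_0\in\partial K$. Put
\[
\beta=\frac{\varphi_0-\varphi_0(x_0)}{|\nabla\varphi_0(x_0)|}+d(x_0,\cdot)^2,\qquad K_D=K\cap\{\beta\le D\}.
\]
Then $\beta\ge0$ on $K$, $|\nabla\beta(x_0)|=1$, and $K_D$ shrinks to $x_0$ as $D\to0$. We will show that all points near $x_0$ are local, which contradicts $x_0\in K_0$.

\subsection{Small carriers near $x_0$}

\begin{lemma}\label{lem:edge}
Let $\eta>0$. If $D$ is small enough, each $x\in K_D$ is carried by $\overline B(x,\eta D)$.
\end{lemma}

\begin{proof}
Let $\varphi_1$ be a Carleman weight near $K$. Consider a maximum point of $h_{Wv}+\varphi_1$ on a compact neighborhood of $K$. At this point $h_{Wv}\le h_v$, either because it lies outside $K$, or by Lemma \ref{lem:max}(a) and \eqref{eq:LW}. Shrinking the neighborhood gives $\max_K(h_{Wv}+\varphi_1)\le\max_K(h_v+\varphi_1)$. Apply this to all positive multiples of $\varphi_1$. If $\varphi_2$ is another Carleman weight near $K$, Lemma \ref{lem:peel} shows that $x\in K$ is carried by
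\begin{equation}\label{eq:sum}
\{y\in K:\varphi_1(x)+\varphi_2(y)\le\max_K(\varphi_1+\varphi_2)\}.
\end{equation}

We use logarithmic weights with a pole $a\notin K$ close to $x_0$. By moving critical points we find a positive smooth function on $M_3\setminus\{x_0\}$, without critical points, which equals $d(x_0,\cdot)$ near $x_0$. Add to it $\chi\,(d(a,\cdot)-d(x_0,\cdot))$, where $\chi$ is a fixed cutoff at $x_0$. This gives a function $\mathsf r$ with the same properties relative to $a$. For planes $\Pi\ni\nabla\mathsf r$, the quantity $\tr_\Pi\nabla^2\mathsf r-|\nabla\mathsf r|^2/\mathsf r$ is bounded, uniformly in $a$. Let $H_\pm'(t)=\pm e^{\pm C_1t}/t$, so that $H_\pm''+H_\pm'/t=C_1|H_\pm'|$. For large $C_1$ we obtain Carleman weights
\[
\varphi_\pm=H_\pm(\mathsf r)=\pm\log\mathsf r+O(\mathsf r)\quad\text{on }M_3\setminus\{a\}.
\]

Fix a small $\delta>0$. Suppose that $x\in K_D$, $d(a,K)\ge D/2$ and $d(a,x)\le3D$. On $K$ we have $\varphi_-+(1-\delta)\varphi_+\le-\delta\log(D/2)+o(1)$ as $D\to0$. Use \eqref{eq:sum} with the weights $\varphi_-$ and $(1-\delta)\varphi_+$, in both orders. For small $D$ it follows that $x$ is carried by each of the sets
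\[
\{y\in K:d(a,y)\le(1+C\delta)d(a,x)\},\qquad\{y\in K:d(a,y)\ge(1-C\delta)d(a,x)\}.
\]

Take normal coordinates at $x$ with $\nabla\beta(x)$ in the direction $e_1$, and divide them by $D$. In any fixed bounded region the rescaled metric tends to the Euclidean one as $D\to0$, and $K\subset\{y_1\ge-1-o(1)\}$. Choose the poles $a_0=-2e_1$ and $a_{\pm l}=a_0\pm e_l$ for $2\le l\le n$. For any small $\epsilon>0$ and all sufficiently small $D$, the point $x$ is carried by $K\setminus B_0$ and by $K\cap B_{\pm l}$, where
\[
B_0=\{|y-a_0|^2<4-\epsilon\},\qquad B_{\pm l}=\{|y-a_{\pm l}|^2\le5+\epsilon\}.
\]
For nonzero indices $l,l'$, the sets $B_0\setminus B_l$ and $\hM\setminus(B_l\cup B_{l'})$ are connected and meet the connected set $\hM\setminus K$. So the pairwise unions of these carriers are full, and their intersection carries $x$ by Lemma \ref{lem:intersect}. A point of the intersection satisfies
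\[
4-\epsilon\le|y-a_0|^2\le4+\epsilon-2|y_l|\quad(2\le l\le n),\qquad y_1\ge-3/2,
\]
and hence $|y|\le C\epsilon$.
\end{proof}

\subsection{Shrinking the carriers}
The next lemma is a maximum principle for the radius of a carrier.

\begin{lemma}\label{lem:shrink}
Let $\tilde g$ be conformal to $g$, with closed balls $\tilde B(x,R)$. Suppose that $\tilde B(x_*,2R)$ is a normal ball in $M_2^{\mathrm{int}}$ on which $\tilde g$ has negative curvature. If every $x$ near $x_*$ is carried by $\tilde B(x,R)$, then there is $R'<R$ such that every $x$ near $x_*$ is carried by $\tilde B(x,R')$.
\end{lemma}

\begin{proof}
All metric notions in this proof refer to $\tilde g$. Let $\gamma$ be a unit speed geodesic from $x_*$, and let $y_*=\gamma(R)$. Take a small hypersurface normal to $\gamma$ at $\gamma(R/2)$, with vanishing second fundamental form at that point. Let $b$ be its signed distance function near $\gamma([0,R])$, shifted so that $b(\gamma(t))=t-R$. Since the curvature is negative, the Riccati equation shows that $b$ is smooth and that $\nabla^2b$ on $\dot\gamma^\perp$ is positive definite at $y_*$ and negative definite at $x_*$. Hence $b$ is a Carleman weight on a small closed ball $U$ around $y_*$, and $-b$ is a Carleman weight near $x_*$.

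For $x$ near $x_*$ and $y\in U$ we have $b(y)-b(x)\le d(x,y)$, with equality only along gradient lines of $b$. In particular $b<0$ on $\partial U\cap\tilde B(x_*,R)$. Choose $\delta>0$ and then a small $\ell\in(0,\delta)$ so that $b\le-3\delta$ on $\partial U\cap E$, where $E=\tilde B(x_*,R+\ell)$. Let $\tilde\varphi_0$ be an increasing affine function of $\varphi_0$ with values in $(-2\delta,-\delta)$. Put $\varphi=\max(b,\tilde\varphi_0)$ in $U$ and $\varphi=\tilde\varphi_0$ elsewhere. This function is admissible near $E$. For small $\theta>0$ and $\ell$, the function
\[
\varphi_1=-(b+R)-\theta\,d(x_*,\cdot)^2
\]
is a Carleman weight on $\tilde B(x_*,\ell)$, and this ball does not meet $U$.

Suppose that $h_v\le t\varphi$ on $E$. For $x\in\tilde B(x_*,\ell)$ the hypothesis gives
\[
h_{Wv}(x)\le t\max(b(x)+R,-\delta)=t(b(x)+R).
\]
So $h_{Wv}+t\varphi_1\le-t\theta\ell^2$ on $\partial\tilde B(x_*,\ell)$. At an interior maximum point, Lemma \ref{lem:max}(a) and \eqref{eq:LW} give $h_{Wv}+t\varphi_1\le h_v+t\varphi_1\le t(\ell-\delta)$. Since $\varphi_1(x_*)=0$, we conclude that $h_{Wv}\le-tc$ in a neighborhood of $x_*$, where $c>0$ and the neighborhood do not depend on $t$ or $v$.

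By Lemma \ref{lem:peel}, each $x$ in this neighborhood is carried by $E\cap\{\varphi\le-c\}$. This set omits a neighborhood of $\gamma([R,R+\ell])$. So $x$ is carried by
\[
E_\gamma=E\setminus\{\exp_{x_*}(t\xi):t>R-c_\gamma,\ \xi\in O_\gamma\}
\]
for some $c_\gamma>0$ and some open neighborhood $O_\gamma$ of $\dot\gamma(0)$ in the unit sphere. Finitely many $O_\gamma$ cover the sphere. The sets $E_\gamma$ and their unions are star shaped in normal coordinates, hence full. By Lemma \ref{lem:intersect}, all points near $x_*$ are carried by $\tilde B(x_*,R-c')$ for some $c'>0$. Take $R'=R-c'/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Define $F$ by $F'/F=\sqrt{t^2+2}-t$ and $F(0)=1$. Then $F$ is increasing, $F(t)\sim ct$ as $t\to+\infty$, and $F'$ is bounded. For $0<\sigma\le D$ put
\[
r_\sigma=\sigma F\Big(\frac{\beta-D/2}{\sigma}\Big),\qquad g_\sigma=r_\sigma^{-2}g .
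\]
As a function of $\beta$, the exponent $\psi=-\log r_\sigma$ satisfies
\[
|\psi'|\ge\frac{\psi''}{|\psi'|}=\big((\beta-D/2)^2+2\sigma^2\big)^{-1/2}.
\]
By Lemma \ref{lem:conf}, if $D$ is small, all the metrics $g_\sigma$ are negatively curved within $g$-distance $D$ of $K_D$. There we have $|\nabla r_\sigma|\le C$ and $r_\sigma\le CD$.

In coordinates centered at $x\in K_D$ and divided by $r_\sigma(x)$, the metric $g_\sigma$ and its inverse are bounded in $C^1$ on a ball of fixed size. Thus $g_\sigma$ has no short geodesic loops at $x$, and it has no conjugate points in this ball. So there is $R_0>0$, independent of $D$, $\sigma$ and $x\in K_D$, such that the closed $g_\sigma$-ball $B_\sigma(x,2R_0)$ is a normal ball of negative curvature.

For $x\in K_D$ we have $r_\sigma(x)\ge cD$ if $\sigma=D$ or if $\beta(x)\ge3D/4$. By Lemma \ref{lem:edge} we can fix $D$ so small that in both cases $x$ is carried by $B_\sigma(x,R_0/2)$.

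Let $\mathcal S(\sigma,R)$ be the statement that every $x\in K_D$ is carried by $B_\sigma(x,R)$. We claim that $\mathcal S(\sigma,R_0)$ implies $\mathcal S(\sigma,R_0/2)$. Otherwise there is a smallest $R\in(R_0/2,R_0]$ for which $\mathcal S(\sigma,R)$ holds. Near a point of $K_D$ with $\beta<D$, every point either belongs to $K_D$ or is local, so Lemma \ref{lem:shrink} gives a smaller radius there. Near a point with $\beta=D$, the radius $R_0/2$ suffices for the points of $K_D$. By compactness $R$ can be decreased, which proves the claim.

Now $\mathcal S(D,R_0/2)$ holds. Also $\mathcal S(\sigma,R_0/2)$ implies $\mathcal S(\sigma',R_0)$ for $\sigma'$ close to $\sigma$, uniformly for $\sigma$ in compact subsets of $(0,D]$. Therefore $\mathcal S(\sigma,R_0/2)$ holds for all $\sigma\in(0,D]$. If $\beta(x)\le D/2$, then $r_\sigma(x)\le\sigma$, and the balls $B_\sigma(x,R_0/2)$ shrink to $x$ as $\sigma\to0$. So all points of $K_{D/2}$ are local. The points outside $K$ are local too, and hence $x_0\notin K_0$. This contradiction completes the proof.
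\end{proof}

\end{document}
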